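\documentclass{amsart}
\usepackage{amssymb}
\usepackage[margin=1.2in]{geometry}
\usepackage{hyperref}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\BB}{\mathbb{B}}
\newcommand{\Ser}{\mathbb{S}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\G}{\Gamma}
\newcommand{\del}{\partial}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\str}{str}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\per}{per}
\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\Hdg}{Hdg}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\corank}{corank}
\DeclareMathOperator{\ch}{ch}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}[equation]{Theorem}
\newtheorem*{introthm*}{Theorem}
\newtheorem*{introcor*}{Corollary}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{lem}[equation]{Lemma}
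\newtheorem{prop}[equation]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[equation]{Definition}
\newtheorem{ex}[equation]{Example}
\theoremstyle{remark}
\newtheorem{rem}[equation]{Remark}

\begin{document}

\begin{abstract}
Let $V$ and $W$ be isolated hypersurface singularities over $\C$. Using the Chern-Weil formula for matrix factorizations, we show that an orbifold equivalence between $V$ and $W$ induces maps between their Brieskorn lattices in both directions. We prove the converse when the coranks of $V$ and $W$ add up to at most four. This classifies plane curve singularities up to orbifold equivalence, and it shows that the central charge is not a complete invariant.
\end{abstract}

\title[A period criterion for orbifold equivalence]{A period criterion for the orbifold equivalence of hypersurface singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
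\tableofcontents

\section{Introduction}

The aim of this paper is to decide when two isolated hypersurface singularities are orbifold equivalent. We start by describing the problem.

The prototype of an orbifold equivalence comes from a finite group action: matrix factorizations of the $D_{d+1}$ singularity may be described as $\Z/2$-equivariant matrix factorizations of the $A_{2d-1}$ singularity. Carqueville-Runkel \cite{CR} found a generalization in which no group appears. Let $V(x_1, \dots, x_m)$ and $W(y_1, \dots, y_n)$ be \emph{potentials}, i.e., functions with an isolated critical point at the origin. A matrix factorization $X = (P, \delta)$ of $W - V$ has two \emph{quantum dimensions}. By a formula of Carqueville-Murfet \cite{CM}, they are, up to sign, the residues
$$
\Res \left[ \frac{s_X \, dy}{\del_{y_1} W, \dots, \del_{y_n} W} \right]
\quad \text{and} \quad
\Res \left[ \frac{s_X \, dx}{\del_{x_1} V, \dots, \del_{x_m} V} \right],
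$$
where
$$
s_X = \str(\del_{x_1}\delta \cdots \del_{x_m} \delta \, \del_{y_1} \delta \cdots \del_{y_n} \delta).
$$
One calls $V$ and $W$ \emph{orbifold equivalent} if both quantum dimensions are invertible for some $X$. In this case the matrix factorizations of either potential are the modules over a separable Frobenius algebra built from the other.

Two necessary conditions are known \cite{CR}. The numbers $m$ and $n$ must have the same parity, and quasi-homogeneous potentials related by a graded factorization must have the same central charge. Carqueville-Ros Camacho-Runkel \cite{CRR} classified the simple singularities up to orbifold equivalence, and found that for these the two conditions are also sufficient. Newton-Ros Camacho \cite{NR} and Recknagel-Weinreb \cite{RW} constructed further equivalences, notably between strangely dual unimodal singularities. These results rest on finding the matrix $\delta$ explicitly, and Kluck-Ros Camacho \cite{KR} explain why such searches soon become infeasible. To our knowledge, no other obstruction has been available. The classification has therefore remained open beyond the simple singularities, even in two variables, and so has the question of whether parity and central charge always suffice.

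Our approach starts from the Chern-Weil formula of Brown-Walker \cite{BW1}. The function $s_X$ represents the Chern character of $X$ in Hochschild homology \cite{PV}. The formula of \cite{BW1} lifts this class to negative cyclic homology, where it becomes the class of the form $\tr(\exp(-R))$ in a twisted de Rham complex with a parameter $u$. For a potential $f$ in $n$ variables, the cohomology of this complex is the \emph{Brieskorn lattice}
$$
H_f = \Omega^n[[u]] \big/ (u d - df)\, \Omega^{n-1}[[u]].
$$
The quantum dimensions only involve the reduction of the Chern character modulo $u$. The lift carries more information, because elements of $H_f$ have periods.

In more detail, let $\G_f^*$ denote the reduced rational cohomology of the Milnor fiber of $f$. The integrals $\int e^{-f/u} \omega$ identify $H_f$ with a module of formal series in $u$ with coefficients in $\G_f^* \otimes \C$. Assume $n - m = 2k$ is even. We define a \emph{morphism} $V \to W$ to be a $\Q$-linear map $\phi: \G_V^* \to \G_W^*$ such that
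$$
u^k \phi(H_V) \subseteq H_W.
$$
We call $\phi$ \emph{dominant} if $u^k\phi(dx_1 \cdots dx_m)$ is congruent modulo $u$ to a volume form.

\begin{introthm*}[see Theorem~\ref{mainthm} below]
Let $V$ and $W$ be potentials in $m$ and $n$ variables. If they are orbifold equivalent, then $n-m$ is even, and there are dominant morphisms $V \to W$ and $W \to V$. The converse holds in each of the following cases:
\begin{enumerate}
\item[(a)] $\corank(V) + \corank(W) \le 4$;
\item[(b)] $V$ and $W$ are quasi-homogeneous, $m + n \ge 4$, and the Hodge conjecture holds for the weighted projective hypersurface $\{V = W\}$.
\end{enumerate}
\end{introthm*}

Case (a) gives an unconditional classification of all plane curve singularities, quasi-homogeneous or not, and of their suspensions. We do not prove the converse outside of cases (a) and (b).

For quasi-homogeneous curves the answer has a classical form. If $f(x,y)$ is quasi-homogeneous and not a node, then $\omega_f = dx\,dy/df$ is a holomorphic form on the smooth compactification of the curve $f = 1$. Let $A_f$ be the smallest quotient of the Jacobian of this curve, up to isogeny, from which $\omega_f$ is pulled back.

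\begin{introcor*}[see Corollary~\ref{curves} below]
Two such potentials $V$ and $W$ are orbifold equivalent if and only if they have the same central charge and some isogeny $A_V \to A_W$ pulls $\omega_W$ back to a multiple of $\omega_V$.
\end{introcor*}

\begin{ex}
The potentials $xy(x-y)(x - \lambda y)$, for $\lambda \ne 0, 1$, all have the same central charge. Two of them are orbifold equivalent exactly when the associated elliptic curves are isogenous. Thus parity and central charge do not suffice. Similarly, the Berglund-H\"ubsch transposes $x^3y + y^4$ and $x^3 + xy^4$ are not orbifold equivalent. See Examples \ref{elliptic} and \ref{transpose}.
\end{ex}

\begin{rem}
It is known that Chern characters of matrix factorizations are rational and of Hodge type; see Efimov \cite{Efi} and Brown-Walker \cite{BW2}. The topological class we attach to a factorization is of the kind used by Buchweitz-van Straten \cite{BvS}. We give a short direct proof of what we need from the Chern-Weil formula, in the spirit of Quillen \cite{Qui}.

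The converse direction rests on Theorem \ref{existence}, a version for germs of the Hodge conjecture for matrix factorizations proposed in \cite{Efi}. For homogeneous polynomials, the relation with the classical Hodge conjecture is established in \cite{BW3}, and case (b) follows the same lines. For case (a) we apply the exponential sequence to a punctured neighborhood of the singular point, an idea that goes back to Mumford \cite{Mum}.
\end{rem}

Sections \ref{mf} and \ref{lattices} collect background on matrix factorizations and Brieskorn lattices. In Section \ref{chern} we compute the periods of the Chern character. Section \ref{main} contains the proofs of the main theorem and its corollary, and Section \ref{examples} works out examples. The existence statement, Theorem \ref{existence}, is proved in Appendix \ref{app}.

\vskip\baselineskip
\noindent{\bf Notational conventions:}
\begin{itemize}
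\item $\cO_n$ is the ring of convergent power series in $n \ge 1$ variables, $\fm$ is its maximal ideal, and $\Omega^j$ is the module of germs of holomorphic $j$-forms. We abbreviate $dx_1 \wedge \cdots \wedge dx_n$ to $dx$.
\item A \emph{potential} is an element $f \in \fm^2$ with an isolated critical point. Its \emph{corank} is that of its Hessian at $0$. We set $J_f = \cO_n/(\del_1 f, \dots, \del_n f)$ and $\Omega_f = \Omega^n/df \wedge \Omega^{n-1} = J_f \, dx$.
\item A potential is \emph{quasi-homogeneous} if it is a polynomial of weight $1$ for some positive rational weights $q_1, \dots, q_n$ on the variables. The form $dx_i$ has weight $q_i$. We set $q(f) = \sum q_i$. The \emph{central charge} is $\hat{c}(f) = n - 2q(f)$.
\item Homology and cohomology of spaces have rational coefficients unless otherwise indicated.
\end{itemize}

\section{Matrix factorizations and orbifold equivalence}
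\label{mf}

\subsection{Basic definitions}

Let $F$ be a potential in $N$ variables. A \emph{matrix factorization} of $F$ is a pair $X = (A, B)$ of square matrices over $\cO_N$ with $AB = BA = F$. We write
$$
\delta = \begin{pmatrix} 0 & A \\ B & 0 \end{pmatrix}
$$
for the associated odd endomorphism of a free $\Z/2$-graded module, and we set $X[1] = (B, A)$. If $F$ is quasi-homogeneous, we call $X$ \emph{graded} when its entries are polynomials and $\delta$ has weight $1/2$ for some rational weights on the basis vectors. Define
$$
s_X = \str(\del_1 \delta \cdots \del_N \delta) \in J_F.
$$
This element vanishes when $N$ is odd.

\begin{defn}[\cite{CM, CR, CRR}]
Let $V(x_1, \dots, x_m)$ and $W(y_1, \dots, y_n)$ be potentials, and let $X$ be a matrix factorization of $W - V$. Its \emph{quantum dimensions} are
$$
\dim_l(X) = \Res \left[ \frac{s_X \, dy}{\del_{y_1} W, \dots, \del_{y_n} W} \right] \in J_V,
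\qquad
\dim_r(X) = \Res \left[ \frac{s_X \, dx}{\del_{x_1} V, \dots, \del_{x_m} V} \right] \in J_W.
$$
We say $V$ and $W$ are \emph{orbifold equivalent}, and write $V \sim W$, if both are units for some $X$.
\end{defn}

\begin{rem}
We have dropped signs that depend only on $m$ and $n$. The references use polynomial factorizations and their direct summands. These give factorizations of germs, so our obstructions apply to them. In the quasi-homogeneous setting of \cite{CRR, RW} one asks for graded factorizations, and in that setting we will produce graded ones.
\end{rem}

\subsection{The Chern-Weil form}

Suppose $N = 2p$. A matrix factorization of $F$ is a perfect module over the curved algebra $(\cO_N, -F)$. For the flat connection given by the standard basis, the curvature of \cite{BW1} is $R = d\delta$. The component of top degree of the Chern-Weil form $\tr(\exp(-R))$ is
\begin{equation} \label{cw}
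ch(X) = \frac{1}{N!} \str\big((d\delta)^{N}\big) = \frac{2}{(2p)!} \tr\big((dA \wedge dB)^p\big) \in \Omega^N;
\end{equation}
see \cite[Theorem 5.7 and Example 6.1]{BW1}. We take \eqref{cw} as the definition of $ch(X)$. It is additive on direct sums, and $ch(X[1]) = -ch(X)$.

The following fact is well known (cf.\ \cite{PV}).

\begin{lem} \label{alternating}
The class of $ch(X)$ in $\Omega_F$ is $s_X \, dx$.
\end{lem}

\begin{proof}
Set $h_i = \del_i \delta$. We must check that $\str(h_1 \cdots h_N) \in J_F$ is alternating in the indices. Differentiating $\delta^2 = F$ gives the following identities of graded commutators:
$$
[\delta, h_i] = \del_i F, \qquad [h_i, h_j] = \del_i \del_j F - [\delta, \del_i \del_j \delta].
$$
Let $\Pi$ be a product of the $h_i$ over a proper subset $I$ of the indices, and choose $l \notin I$. Then
$$
\del_l F \cdot \str(\Pi) = \str([\delta, h_l] \Pi) = \pm \str(h_l [\delta, \Pi]) \in (\del_i F : i \in I).
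$$
The partial derivatives form a regular sequence, so $\str(\Pi) = 0$ in $J_F$.

Now replace two adjacent factors of $h_1 \cdots h_N$ by their commutator $[h_i, h_j]$. The term $\del_i\del_j F$ contributes a multiple of some $\str(\Pi)$. The term $[\delta, \del_i\del_j\delta]$ contributes the supertrace of a commutator, since $\delta$ commutes with every $h_l$ over $J_F$. Both contributions vanish.
\end{proof}

\begin{rem} \label{operations}
We will use two operations on factorizations.
\begin{enumerate}
\item The pair $X' = (-A, B)$ is a factorization of $-F$, and $s_{X'} = \pm s_X$. Thus, if $X$ is a factorization of $W - V$, then $X'$ is one of $V - W$, and $\dim_r(X') = \pm \dim_l(X)$.
\item Let $v, w$ be new variables. The tensor product $X \otimes (v, w)$ is a factorization of $F + vw$. The derivatives of its differential with respect to $v$ and $w$ anticommute with all the other derivatives. It follows that $ch(X \otimes (v,w)) = \pm\, ch(X) \wedge dv \wedge dw$.
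\end{enumerate}
\end{rem}

\section{Brieskorn lattices and periods}
\label{lattices}

\subsection{The period map}

Let $f$ be a potential in $n$ variables. Write $M_t$ for its Milnor fiber over a small $t > 0$. Set $\G_f = \widetilde{H}_{n-1}(M_t)$, let $\G_f^*$ be its dual, and let $\tau$ denote the monodromy.

For $\omega \in \Omega^n$ and $\gamma \in \G_f$, the integral $\int_{\gamma(t)} \omega/df$ of the Gelfand-Leray form is a convergent series in the functions $t^{\alpha - 1}(\log t)^j$, where $\alpha \in \Q_{>0}$. Applying $\int_0^\infty e^{-t/u}(-)\,dt$ to each term gives an element $\per(\omega)(\gamma)$ of the ring
$$
\Ser = \C((u))[u^{1/2}, u^{1/3}, \dots][\log u].
$$
This is the asymptotic expansion of $\int e^{-f/u}\omega$ over the thimble swept out by $\gamma$. The transform of $t^{\alpha-1}(\log t)^j$ is a nonzero multiple of $u^\alpha (\log u)^j$, plus terms with the same power of $u$ and lower powers of $\log u$.

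The next theorem gathers classical results of Brieskorn, Sebastiani, Malgrange, Pham and K.~Saito. See \cite[Part III]{AGV}, \cite{Pham}, \cite{Sai} and \cite[Section 8.1]{Her}.

\begin{thm} \label{classical}
Let $f$ and $g$ be potentials in disjoint sets of variables.
\begin{enumerate}
\item The $\C[[u]]$-module $H_f$ is free of rank $\dim \G_f$, and $H_f/uH_f = \Omega_f$. The map $\per$ induces an isomorphism $H_f \otimes_{\C[[u]]} \Ser \cong \G_f^* \otimes_\Q \Ser$.
\item Products of forms and of thimbles give isomorphisms $H_f \otimes_{\C[[u]]} H_g \cong H_{f+g}$ and $\G_f \otimes \G_g \cong \G_{f+g}$. They are compatible with $\per$.
\item Intersection of thimbles gives a perfect pairing $\langle - , - \rangle: \G_f^* \times \G_{-f}^* \to \Q$. The formula
$$
K(\omega, \omega') = u^{-n} \langle \per \omega, \per \omega' \rangle
$$
defines a perfect pairing $H_f \times H_{-f} \to \C[[u]]$. Modulo $u$, it is a nonzero constant times the Grothendieck residue pairing on $\Omega_f$.
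\end{enumerate}
\end{thm}

From now on we regard $H_f$ as a submodule of $\G_f^* \otimes \Ser$.

\subsection{Hodge classes and morphisms}

\begin{defn}
Let $F$ be a potential in $2p$ variables. A \emph{Hodge class} of $F$ is an element $c \in \G_F^*$ such that $u^p c \in H_F$. These form a $\Q$-vector space $\Hdg(F)$.
\end{defn}

\begin{defn}
Let $V$ and $W$ be potentials in $m$ and $n = m + 2k$ variables. A \emph{morphism} $V \to W$ is a $\Q$-linear map $\phi: \G_V^* \to \G_W^*$ with $u^k \phi(H_V) \subseteq H_W$. We write $\overline{\phi}: \Omega_V \to \Omega_W$ for the reduction of $u^k\phi$ modulo $u$. The morphism is \emph{dominant} if $\overline{\phi}(dx)$ generates the $J_W$-module $\Omega_W$.
\end{defn}

Set $F = W - V$ and $2p = m + n$. By Theorem \ref{classical}, we have
$$
\G_F^* = \G_W^* \otimes \G_{-V}^* = \Hom(\G_V^*, \G_W^*).
$$
Let $\phi_c$ denote the linear map corresponding to $c \in \G_F^*$.

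\begin{lem} \label{dictionary}
The class $c$ is a Hodge class if and only if $\phi_c$ is a morphism. In that case, let $g \, dx \wedge dy$ be the image of $u^pc$ in $\Omega_F$. Then $\overline{\phi_c}(dx)$ is a nonzero constant times
$$
\Res \left[ \frac{g \, dx}{\del_{x_1} V, \dots, \del_{x_m} V} \right] dy.
$$
\end{lem}

\begin{proof}
Choose a basis $\{\omega_j\}$ of $H_V$, and let $\{\eta_j\}$ be the basis of $H_{-V}$ dual to it under $K$. By Theorem \ref{classical}(1), we may write $u^p c = \sum \xi_j \otimes \eta_j$ with unique $\xi_j \in \G_W^* \otimes \Ser$. By part (2), $c$ is a Hodge class exactly when every $\xi_j$ lies in $H_W$.

Contracting with $K(\omega_j, -)$ gives $\xi_j = u^{p - m} \phi_c(\omega_j)$, and $p - m = k$. This proves the first assertion. The second follows by reducing the same contraction modulo $u$ and using part (3).
\end{proof}

\subsection{Quasi-homogeneous potentials}

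Suppose $f$ is quasi-homogeneous. We may then take the Milnor fiber to be the affine hypersurface $f = 1$, and $\tau$ to be the automorphism $(x_i) \mapsto (e^{2\pi i q_i}x_i)$.

Let $P_\alpha(f) \subseteq \G_f^* \otimes \C$ be the span of the classes $[\omega/df]$ of the forms $\omega$ of weight $\alpha$. It lies in the $e^{2\pi i \alpha}$-eigenspace of $\tau$. For such a form, $\per(\omega)$ is a nonzero multiple of $u^\alpha [\omega/df]$. Hence
$$
H_f = \prod_\alpha u^\alpha P_\alpha(f).
$$
The first nonzero space is $P_{q(f)}(f)$, which is spanned by $\omega_f = [dx/df]$. The later ones contribute only to the submodule $\fm\Omega_f$ of $\Omega_f$. Comparing powers of $u$, we get:

\begin{lem} \label{graded}
Let $V$ and $W$ be quasi-homogeneous, with $n = m + 2k$. A linear map $\phi: \G_V^* \to \G_W^*$ is a morphism if and only if $\phi(P_\alpha(V)) \subseteq P_{\alpha + k}(W)$ for all $\alpha$. A morphism is dominant if and only if $\hat{c}(V) = \hat{c}(W)$ and $\phi(\omega_V) \ne 0$. In this case $\phi(\omega_V)$ is a multiple of $\omega_W$.
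\end{lem}

Let $Z_f = (f^{-1}(0) \setminus \{0\})/\C^*$. This is a projective variety with quotient singularities, so its cohomology carries pure Hodge structures. We need the following results of Griffiths \cite{Gri} and Steenbrink \cite{Ste}.

\begin{thm} \label{steenbrink}
Let $f$ be quasi-homogeneous in $n$ variables.
\begin{enumerate}
\item If $n \ge 3$, the residue map is an isomorphism $(\G_f^*)^\tau \cong H^{n-2}_{\mathrm{prim}}(Z_f)$. For $j \in \Z$, it carries $P_j(f)$ onto the step $\mathsf{F}^{n-1-j}$ of the Hodge filtration.
\item If $n = 2$, let $C_f$ be the smooth compactification of the curve $f = 1$. Then $\G_f^* = H^1(C_f) \oplus (\G_f^*)^\tau$. For $\alpha \ge 1$, the space $P_\alpha(f)$ is the whole $e^{2\pi i \alpha}$-eigenspace. For $0 < \alpha < 1$, it is the part of that eigenspace lying in $H^{1,0}(C_f)$.
\end{enumerate}
\end{thm}

\section{The Chern character as a Hodge class}
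\label{chern}

Let $F$ be a potential in $2p$ variables, and let $X = (A,B)$ be a factorization of $F$. Choose a small open Milnor ball $\BB$, and set $Y = \BB \cap F^{-1}(0)$ and $U = Y \setminus \{0\}$. Let $L \subseteq U$ be the link in a smaller sphere $S$. The inclusion $L \subseteq U$ is a homotopy equivalence, and we use such equivalences to identify cohomology groups when $\BB$ is shrunk.

The matrix $A$ is invertible on $\BB \setminus Y$. Set $\theta = dA \cdot A^{-1}$. The closed form
$$
\frac{(-1)^p}{(2\pi i)^p} \frac{(p-1)!}{(2p-1)!} \tr(\theta^{2p-1})
$$
represents, up to sign, the component of degree $2p-1$ of the topological Chern character of $[A] \in K^1(\BB \setminus Y)$. Its class $\widetilde{c}(X) \in H^{2p-1}(\BB \setminus Y)$ is therefore rational. Let $c(X) \in \G_F^*$ be the restriction of $\widetilde{c}(X)$ to the Milnor fiber.

\begin{prop} \label{periods}
We have $\per(ch(X)) = (2\pi i u)^p \, c(X)$. In particular, $c(X)$ is a Hodge class.
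\end{prop}

\begin{proof}
Where $F \ne 0$, we have $B = FA^{-1}$, and so
$$
dA \wedge dB = -(dF \wedge \theta + F \theta^2).
$$
The two summands commute, and the first has square zero. Also $\tr(\theta^{2p}) = 0$, by cyclic invariance of the trace. Substituting into \eqref{cw} gives
$$
ch(X) = \frac{(-1)^p}{(2p-1)!} F^{p-1} \, dF \wedge \tr(\theta^{2p-1}).
$$
The form $\tr(\theta^{2p-1})$ is closed, so its integral over $\gamma(t)$ does not depend on $t$. It remains to note that $\int_0^\infty e^{-t/u} t^{p-1} dt = (p-1)!\, u^p$.
\end{proof}

Combining this with Lemmas \ref{alternating} and \ref{dictionary}, we obtain:

\begin{cor} \label{qdim}
Let $X$ be a factorization of $W - V$, where $m + n$ is even. Then $\phi_{c(X)}$ is a morphism $V \to W$. It is dominant if and only if $\dim_r(X)$ is a unit.
\end{cor}

Next we compare $c(X)$ with the sheaf $\coker(A)$. Since $dF$ does not vanish on $U$, the identity $[\delta, \del_i\delta] = \del_i F$ shows that $\ker A = \im B$ and $\ker B = \im A$ at each point of $U$. Thus $\coker(A)$ is a vector bundle on $U$. Set
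$$
\kappa(X) = \ch_{p-1}(\coker(A)|_L) \in H^{2p-2}(L).
$$

\begin{prop} \label{tube}
Assume $p \ge 2$. There is a linear map, defined on the span of all the classes $c(X)$, that sends $c(X)$ to $\kappa(X)$.
\end{prop}

\begin{proof}
The Milnor fiber has no cohomology in degree $2p-2$. By the Wang sequence, the restriction map $H^{2p-1}(\BB \setminus Y) \to \G_F^*$ is injective. So it suffices to recover $\kappa(X)$ linearly from $\widetilde{c}(X)$. Choose a tubular neighborhood $L \times \Delta$ of $L$ in $S$ on which $F$ is the projection to the disk $\Delta$. We claim that the component of $\widetilde{c}(X)|_{L \times \del\Delta}$ in $H^{2p-2}(L) \otimes H^1(\del \Delta)$ is $\kappa(X)$, up to a sign depending only on $p$.

Choose a smooth subbundle $E'$ of the trivial bundle on $L \times \Delta$ that is complementary to $\im A$ along $L$. After shrinking $\Delta$, the matrix $B$ maps $E'$ isomorphically onto a subbundle $E$. We have $E|_L = \ker A \cong \coker A$. Let $\pi$ be a projection onto $E$, and define
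$$
A_0 = A(1 - \pi) + (B|_{E'})^{-1} \pi.
$$
This matrix is invertible along $L$, hence on $L \times \Delta$ after shrinking $\Delta$ again. The relation $AB = F$ gives
$$
A = A_0 \,(1 - \pi + F\pi).
$$
In $K^1(L \times \del\Delta)$, the class of $A_0$ is pulled back from $L$. The class of $1 - \pi + F\pi$ is the product of $[E|_L]$ with the generator of $K^1(\del\Delta)$. Taking Chern characters proves the claim.
\end{proof}

\section{The main theorem}
\label{main}

\subsection{Statement of the main theorem}

Let $F$ be quasi-homogeneous in $2p \ge 4$ variables. We say that \emph{the Hodge conjecture holds for $Z_F$} if every rational class of type $(p-1,p-1)$ on $Z_F$ is a rational combination of classes of subvarieties. This follows from the usual Hodge conjecture for a resolution of $Z_F$. For $p = 2$ it is therefore true, by the Lefschetz theorem on $(1,1)$-classes.

\begin{thm} \label{mainthm}
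Let $V$ and $W$ be potentials in $m$ and $n$ variables. If $V \sim W$, then $n - m$ is even, and there exist dominant morphisms $V \to W$ and $W \to V$.

Conversely, assume that $n-m$ is even and that such morphisms exist. Then $V \sim W$ in each of the following cases:
\begin{enumerate}
\item[(a)] $\corank(V) + \corank(W) \le 4$;
\item[(b)] $V$ and $W$ are quasi-homogeneous, $m + n \ge 4$, and the Hodge conjecture holds for $Z_{W-V}$.
\end{enumerate}
In case \textup{(b)}, the equivalence is realized by a graded factorization.
\end{thm}

\subsection{Key technical result}

To prove the converse, we need to construct factorizations with a prescribed Chern character.

\begin{thm} \label{existence}
Let $F$ be a potential in $2p$ variables, and assume one of the following:
\begin{enumerate}
\item[(a)] $\corank(F) \le 4$;
\item[(b)] $F$ is quasi-homogeneous, $p \ge 2$, and the Hodge conjecture holds for $Z_F$.
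\end{enumerate}
Then every Hodge class of $F$ has a positive integer multiple of the form $c(X)$. In case \textup{(b)}, $X$ may be taken to be graded.
\end{thm}

The proof occupies Appendix \ref{app}.

\subsection{Proof of the main theorem}

\begin{proof}[Proof of Theorem~\ref{mainthm}]
Suppose both quantum dimensions of $X$ are units. Then $s_X \ne 0$, so $m + n$ is even. By Corollary \ref{qdim}, $\phi_{c(X)}: V \to W$ is dominant. Applying the same corollary to the factorization $X'$ of Remark \ref{operations}(1) gives a dominant morphism $W \to V$.

For the converse, note that $W - V$ and $V - W$ both satisfy the corresponding hypothesis of Theorem \ref{existence}. By Lemma \ref{dictionary}, a dominant morphism $V \to W$ equals $\phi_c$ for a Hodge class $c$ of $W - V$. Some positive multiple of $c$ is $c(X_1)$, and $\dim_r(X_1)$ is a unit by Corollary \ref{qdim}. In the same way, a dominant morphism $W \to V$ gives a factorization of $V - W$ with invertible right quantum dimension. By Remark \ref{operations}(1), we get a factorization $X_2$ of $W - V$ such that $\dim_l(X_2)$ is a unit.

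Now consider $X = X_1 \oplus X_2^{\oplus j}$. The values at the origin of $\dim_l(X)$ and $\dim_r(X)$ are affine functions of $j$, and neither is identically zero. So both are nonzero for $j \gg 0$. In case (b), we may choose $X_1$ and $X_2$ graded, and then $X$ is graded.
\end{proof}

\subsection{Quasi-homogeneous plane curves}

Let $f$ be quasi-homogeneous in two variables with $q(f) < 1$; this excludes only the node. By Theorem \ref{steenbrink}(2), we have $\omega_f \in H^{1,0}(C_f)$. Let $T_f \subseteq H^1(C_f)$ be the smallest Hodge substructure whose complexification contains $\omega_f$. Let $A_f$ be a quotient of the Jacobian of $C_f$ with $H^1(A_f) = T_f$. It is unique up to isogeny.

\begin{cor} \label{curves}
For two such potentials $V$ and $W$, the following are equivalent:
\begin{enumerate}
\item $V \sim W$;
\item some graded factorization of $W - V$ has invertible quantum dimensions;
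\item $\hat{c}(V) = \hat{c}(W)$, and there is an isogeny $A_V \to A_W$ under which $\omega_W$ pulls back to a multiple of $\omega_V$.
\end{enumerate}
\end{cor}

\begin{proof}
The isogeny in (3) exists if and only if there is an isomorphism of Hodge structures $T_V \cong T_W$ matching the lines spanned by $\omega_V$ and $\omega_W$. Clearly (2) implies (1).

Assume (1), and let $\phi: V \to W$ be dominant. Lemma \ref{graded} gives $\hat{c}(V) = \hat{c}(W)$. By the same lemma and Theorem \ref{steenbrink}(2), $\phi$ restricts to a morphism of Hodge structures $H^1(C_V) \to H^1(C_W)$ that sends $\omega_V$ to a nonzero multiple of $\omega_W$. The minimality of $T_V$ and $T_W$ forces $\phi(T_V) = T_W$. A dominant morphism $W \to V$ gives a surjection in the other direction. So $\phi|_{T_V}$ is an isomorphism onto $T_W$, which proves (3).

Assume (3). Polarizable Hodge structures are semisimple, so the isomorphism $T_V \cong T_W$ extends to a morphism of Hodge structures $\psi: H^1(C_V) \to H^1(C_W)$. Choose $d \ge 1$ such that $\tau^d = 1$ for both potentials, and set
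$$
\phi = \sum_{j=0}^{d-1} \tau^j \psi \tau^{-j}.
$$
This is a morphism of Hodge structures commuting with $\tau$. Since $q(V) = q(W)$, the forms $\omega_V$ and $\omega_W$ have the same eigenvalue, and so $\phi(\omega_V) = d \, \psi(\omega_V) \ne 0$. Extend $\phi$ by zero on $(\G_V^*)^\tau$. By Lemma \ref{graded} and Theorem \ref{steenbrink}(2), the result is a dominant morphism $V \to W$. By symmetry there is also one from $W$ to $V$. Since $Z_{W-V}$ is a surface, case (b) of Theorem \ref{mainthm} applies and gives (2).
\end{proof}

\section{Examples}
\label{examples}

\begin{ex} \label{elliptic}
Let $V(x,y)$ be a binary quartic with distinct roots, so that $\hat{c}(V) = 1$. On the curve $V = 1$ we have $\omega_V = \pm\frac{1}{4}(x \, dy - y \, dx)$. The functions $s = y/x$ and $w = x^{-2}$ map $C_V$ onto the genus one curve
$$
E_V: \ w^2 = V(1,s),
$$
and $ds/w$ pulls back to $x\,dy - y\,dx$. So $A_V$ is isogenous to $E_V$. By Corollary \ref{curves}, two such quartics are orbifold equivalent if and only if their curves $E_V$ are isogenous. In particular, there are uncountably many orbifold equivalence classes of potentials in two variables with $\hat{c} = 1$.
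\end{ex}

\begin{ex} \label{transpose}
The exponent matrices of $V = x^3y + y^4$ and $W = x^3 + xy^4$ are transposes of each other, and both potentials have $\hat{c} = 1$. By Example \ref{elliptic}, $A_V$ is isogenous to the curve $w^2 = s + s^4$, which has complex multiplication by $\Q(\sqrt{-3})$.

On the curve $W = 1$ we have $\omega_W = \pm(\frac{1}{3} x \, dy - \frac{1}{6} y \, dx)$. The functions $s = x/y^2$ and $w = y^{-3}$ satisfy $w^2 = s^3 + s$ and $ds/w = y\,dx - 2x\,dy$. So $A_W$ is an elliptic curve with complex multiplication by $\Q(\sqrt{-1})$. We conclude that $V \not\sim W$.
\end{ex}

\begin{ex}
Let $f = x^a + y^b$ with $1/a + 1/b < 1$, and set $d = \operatorname{lcm}(a,b)$. Each character of $\mu_a \times \mu_b$ occurs at most once in $H^1(C_f, \C)$, and $\omega_f$ has the character $\det$. Hence $T_f \otimes \C$ is the sum of the eigenlines for the characters $\det^j$, $j \in (\Z/d)^\times$. The $j$th line is holomorphic exactly when the fractional parts satisfy $\{j/a\} + \{j/b\} < 1$. Thus $T_f$ has dimension one over $\Q(\zeta_d)$, and this inequality gives its CM type.

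For both $(a,b) = (3,4)$ and $(a,b) = (12,2)$, we find $q(f) = 7/12$, $d = 12$, and the CM type $\{1,5\}$. Corollary \ref{curves} therefore recovers the equivalence $E_6 \sim A_{11}$ of \cite{CRR}, without writing down a matrix.
\end{ex}

\begin{ex}
Let $V$ and $W$ be ternary cubics defining smooth plane curves $Z_V$ and $Z_W$. Here $q = 1$. By Theorem \ref{steenbrink}(1), the invariant part of $\G_V^*$ is $H^1(Z_V)$, the space $P_1(V)$ is $H^{1,0}(Z_V)$, and $P_j(V)$ is all of $H^1(Z_V, \C)$ for integers $j \ge 2$. So a dominant morphism $V \to W$ restricts to a nonzero map of Hodge structures $H^1(Z_V) \to H^1(Z_W)$. Conversely, any such map extends by zero to a dominant morphism.

The variety $Z_{W-V}$ is a smooth cubic fourfold, and the Hodge conjecture holds for it by a theorem of Zucker \cite{Zuc}. Hence $V \sim W$ if and only if $Z_V$ and $Z_W$ are isogenous.
\end{ex}

\begin{ex}
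Our last example is not quasi-homogeneous. Consider Arnold's family $E_{12}$,
$$
V_a = x^3 + y^7 + a\,xy^5, \qquad a \in \C.
$$
We claim that $V_a \sim V_b$ if and only if either $a = b = 0$, or $ab \ne 0$ and $b/a$ is an element of $\Q(\zeta_{21})$ of absolute value $1$.

The forms $x^{i-1}y^{l-1} dx\,dy$, with $1 \le i \le 2$ and $1 \le l \le 6$, give a basis of $H_{V_a}$ for every $a$. Their weights are the numbers $j/21$ with
$$
j \in \{10, 13, 16, 17, 19, 20, 22, 23, 25, 26, 29, 32\}.
$$
Let $e_j \in H_{V_0}$ be the class of the form of weight $j/21$. It equals $u^{j/21}$ times an eigenvector of $\tau$. The twelve eigenvalues are the primitive $21$st roots of unity.

The Milnor number is constant in the family, so we may identify every $\G_{V_a}$ with $\G_{V_0}$. Expanding the exponential in the period integral gives
$$
\per_{V_a}(\omega) = \sum_{r \ge 0} \frac{(-a)^r}{r!} \, u^{-r} \per_{V_0}\big((xy^5)^r \omega\big).
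$$
Each step in $r$ raises the exponent of $u$ by $1/21$. Let $H' \subseteq H_{V_0}[u^{-1}]$ consist of the series in which all exponents are at least $12/21$. It is generated by $ue_{10}$ and the $e_j$ with $j \ge 13$. The period of $dx\,dy$ is $e_{10} - au^{-1}e_{32}$ modulo $H'$. The periods of the other basis forms are the $e_j$ plus terms of higher order. It follows that
$$
H_{V_a} = \C[[u]] \cdot (e_{10} - a u^{-1} e_{32}) + H'.
$$

A morphism $V_a \to V_b$ does not change exponents of $u$, so it preserves the eigenlines of $\tau$. It is therefore an element of $\Q[\tau] \cong \Q(\zeta_{21})$. Any such element preserves $H'$. If it acts on $e_{10}$ by $\xi \in \Q(\zeta_{21})$, then it acts on $e_{32}$ by $\overline{\xi}$, because $21$ divides $10 + 32$. So it is a morphism exactly when $a \overline{\xi} = b \xi$, and it is dominant exactly when moreover $\xi \ne 0$. The claim now follows from case (a) of Theorem \ref{mainthm} and Hilbert's Theorem 90.
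\end{ex}

\appendix

\section{Proof of Theorem \ref{existence}}
\label{app}

We keep the notation of Section \ref{chern}. Since $c(X[1]) = -c(X)$, the classes $c(X)$ form a subgroup of $\Hdg(F)$. We need to show that they span $\Hdg(F)$ over $\Q$.

Assume for now that $p \ge 2$. Let $\mathcal{K} \subseteq H^{2p-2}(L)$ be the span of the classes $\kappa(X)$; in case (b) we allow only graded $X$. By Proposition \ref{tube}, it is enough to prove that
\begin{equation} \label{goal}
\dim_\Q \Hdg(F) \le \dim_\Q \mathcal{K}.
\end{equation}

\begin{lem} \label{syzygy}
Let $\mathcal{M}$ be a coherent sheaf on a neighborhood of $0$ in $Y$. Then $\ch_{p-1}(\mathcal{M}|_L) = \kappa(X)$ for some factorization $X$. If $F$ is quasi-homogeneous and $\mathcal{M}$ comes from a graded module, then $X$ may be taken to be graded.
\end{lem}

\begin{proof}
The $2p$th syzygy of the stalk $\mathcal{M}_0$ over $\cO_{Y,0}$ is maximal Cohen-Macaulay or zero. By Eisenbud's theorem \cite{Eis}, it is the cokernel of $A$ for some factorization $X = (A,B)$. In the $K$-theory of $L$, this cokernel differs from $\mathcal{M}$ by trivial bundles. These do not affect $\ch_{p-1}$, since $p \ge 2$. In the graded case, use a graded resolution.
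\end{proof}

\subsection{The quasi-homogeneous case}

Assume (b). By definition, $\Hdg(F)$ consists of the rational classes in $P_p(F)$. By Theorem \ref{steenbrink}(1), it is isomorphic to the space of primitive rational classes of type $(p-1,p-1)$ on $Z_F$.

The map $L \to Z_F$ is a Seifert circle bundle. By the Gysin sequence, pullback to $L$ is injective on $H^{2p-2}_{\mathrm{prim}}(Z_F)$. By hypothesis, each primitive Hodge class is a combination of classes of subvarieties of codimension $p-1$. The class of such a subvariety pulls back to a rational multiple of the class of its cone $C$. The latter is $\ch_{p-1}(\cO_C|_L)$, which lies in $\mathcal{K}$ by Lemma \ref{syzygy}. This proves \eqref{goal}.

\subsection{Four variables}

Now let $F$ be an arbitrary potential in four variables. Thus $U$ is a complex threefold, and $L$ is a closed oriented $5$-manifold. Let $\Lambda \subseteq H_3(L)$ be the space of classes $\gamma_0$ such that
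$$
\int_{\gamma_0} \frac{\omega}{dF} = 0 \quad \text{for every polynomial $4$-form $\omega$.}
$$
The inequality \eqref{goal} follows from the next two propositions.

\begin{prop}
There is an injective linear map $\Hdg(F) \to \Lambda$.
\end{prop}

\begin{proof}
Let $c \in \Hdg(F)$. Under the pairing of Theorem \ref{classical}(3), it corresponds to a cycle $\gamma \in \G_{-F}$, and the map $c \mapsto \gamma$ is injective. For every $\omega \in \Omega^4$, viewed in $H_{-F}$, we have
$$
u^{-2} \per(\omega)(\gamma) = K(u^2 c, \omega) \in \C[[u]].
$$
Hence the series $\int_{\gamma(t)} \omega/dF$ involves only the terms $t, t^2, t^3, \dots$. In particular it is single-valued. The periods separate cycles, by Theorem \ref{classical}(1), so $\gamma$ is invariant under monodromy.

Let $M$ be the compact Milnor fiber of $-F$, whose boundary is identified with $L$. Since $H_4(M, L) = H^2(M) = 0$, the map $H_3(L) \to H_3(M)$ is injective. Its image is the space of invariant cycles, because the variation operator $H_3(M,L) \to H_3(M)$ is an isomorphism \cite[Chapter 2]{AGV}. So $\gamma$ comes from a unique $\gamma_0 \in H_3(L)$.

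Near the boundary, the fibration defined by $F$ is trivial over a full disk around $0$. We may thus represent $\gamma(t)$ by cycles that converge to $\gamma_0$ as $t \to 0$. For polynomial $\omega$ we get
$$
\int_{\gamma_0} \frac{\omega}{dF} = \lim_{t \to 0} \int_{\gamma(t)} \frac{\omega}{dF} = 0.
$$
That is, $\gamma_0 \in \Lambda$.
\end{proof}

\begin{prop}
Poincar\'e duality maps $\Lambda$ into $\mathcal{K}$.
\end{prop}

\begin{proof}
Let $a \in H^2(L) = H^2(U)$ be dual to $\gamma_0 \in \Lambda$. We first show that the image of $a$ in $H^2(U, \cO_U)$ is zero. Represent $a$ by a closed form, and let $\xi$ be its component of type $(0,2)$. For a polynomial $4$-form $\omega$, the form $\omega/dF$ has type $(3,0)$ on $U$, so
\begin{equation} \label{vanish}
\int_L \xi \wedge \frac{\omega}{dF} = \int_L a \wedge \frac{\omega}{dF} = \pm \int_{\gamma_0} \frac{\omega}{dF} = 0.
\end{equation}

Set $\BB^* = \BB \setminus \{0\}$. We use two standard facts about this punctured ball in $\C^4$. First, $H^2(\BB^*, \cO) = 0$. Second, $H^3(\BB^*, \cO)$ is a space of Laurent series in which every exponent is negative. The coefficients of a class are found, up to a nonzero constant, by integrating it against monomial $4$-forms over the sphere $S$.

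By the first fact, the connecting map
$$
\epsilon: H^2(U, \cO_U) \to H^3(\BB^*, \cO)
$$
of the sequence $0 \to \cO \xrightarrow{F} \cO \to \cO_U \to 0$ is injective. The class $\epsilon(\xi)$ is represented by $\overline{\del}\widetilde{\xi}/F$, where $\widetilde{\xi}$ is an extension of $\xi$ to $\BB^*$ such that $\overline{\del}\widetilde{\xi}$ is divisible by $F$. Away from $U$ we have
$$
\frac{\overline{\del}\widetilde{\xi}}{F} \wedge \omega = d\Big(\frac{\widetilde{\xi} \wedge \omega}{F}\Big).
$$
Apply Stokes' theorem to the complement in $S$ of a tube around $L$, and let the tube shrink. This gives
$$
\int_S \epsilon(\xi) \wedge \omega = \pm 2\pi i \int_L \xi \wedge \frac{\omega}{dF},
$$
which is zero by \eqref{vanish}. By the second fact, $\epsilon(\xi) = 0$. Hence the class of $\xi$ is zero.

The exponential sequence on $U$ now shows that a nonzero multiple of $a$ is $c_1(\mathcal{L})$ for a holomorphic line bundle $\mathcal{L}$ on $U$. The theorem of Trautmann and Siu \cite{Tra, Siu} states that a coherent analytic sheaf on the complement of a point extends coherently across the point, provided it has depth at least $3$ everywhere on that complement. It applies to $\mathcal{L}$, because $U$ is smooth of dimension three. So $c_1(\mathcal{L}) \in \mathcal{K}$ by Lemma \ref{syzygy}.
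\end{proof}

\subsection{Potentials of corank at most four}

Let $G$ be a potential in an even number of variables, and let $v,w$ be new variables. The lattice $H_{vw}$ is generated by $u e$, where $e$ is a generator of $\G_{vw}^*$. By Theorem \ref{classical}(2), the map $c \mapsto c \otimes e$ is an isomorphism
$$
\Hdg(G) \cong \Hdg(G + vw).
$$
By Remark \ref{operations}(2) and Proposition \ref{periods}, it sends $c(X)$ to a nonzero rational multiple of $c(X \otimes (v,w))$.

Suppose that $\corank(F) \le 4$ and $p \ge 2$. The splitting lemma gives coordinates in which
$$
F = G + v_1w_1 + \cdots + v_{p-2}w_{p-2},
$$
with $G$ a potential in four variables. The theorem for $F$ then follows from the theorem for $G$.

Finally, suppose that $p = 1$. The theorem holds for $F + vw$. By Kn\"orrer periodicity \cite{Kno}, every factorization of $F + vw$ is isomorphic to one of the form $X \otimes (v,w)$, up to the trivial summands $(1, F+vw)$ and $(F+vw, 1)$. Isomorphisms and trivial summands do not change the class $c$. So the theorem holds for $F$ as well. \qed

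\end{document}
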